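\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{assumptions}[Thm]{Assumptions}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}

\title[Projective spaces among singular varieties]{Projective spaces among singular varieties in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A normal $\QQ$-Gorenstein projective variety of dimension $n$ on which every curve has anticanonical degree greater than $n$ is shown to be $\PP^n$. Nothing more is assumed about the singularities, and the characteristic is arbitrary. The result holds for pairs, and there is a version which involves only the rational curves through a general point.
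\end{abstract}
\maketitle

\section{Introduction}
Throughout, $k$ is an algebraically closed field of characteristic $p\geq 0$. Our starting point is the following theorem, conjectured by Mori and Mukai.

\begin{Thm}[\cite{cmsb} and \cite{ke}]\label{classical}
A smooth complex projective $n$-fold on which every curve has anticanonical degree at least $n+1$ is isomorphic to $\PP^n$.
\end{Thm}

Chen and Tseng \cite{ct} extended this to isolated local complete intersection quotient singularities and, in dimension three, to all normal $\QQ$-Gorenstein varieties. Chen \cite{ch} treated quotient singularities. Fujino, Jovinelly, Lehmann and Riedl \cite{fjlr} treated pairs with an extremal ray of length greater than $n$, under a condition along the non-log-canonical locus. All of this is over $\CC$. In positive characteristic, Kachi and Koll\'ar \cite{kk} obtained the smooth case under the extra hypothesis $(-K_X)^n\geq (n+1)^n$, and Murayama \cite{mu} and Zhuang \cite{zh} characterized $\PP^n$ by Seshadri constants.

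Here we remove the restrictions on the singularities and on the characteristic together. Call a rational curve \emph{covering} if it belongs to an irreducible family of rational curves whose union is dense in $X$.

\begin{Thm}\label{main}
Let $X$ be a normal projective variety of dimension $n$ over $k$, and $\Delta$ an effective $\QQ$-divisor such that $L=-(K_X+\Delta)$ is $\QQ$-Cartier. Assume one of the following.
\begin{enumerate}
\item[(a)] $L$ is nef and not numerically trivial, and $L\cdot C>n$ for every rational curve $C$.
\item[(b)] $L$ is ample, and $L\cdot C\geq n+1$ for every covering rational curve $C$.
\end{enumerate}
Then $X\cong\PP^n$. Moreover $\deg\Delta<1$ in case \textup{(a)}, and $\Delta=0$ in case \textup{(b)}.
\end{Thm}

Quadrics show that the bound in (a) is sharp. We do not know whether $L\cdot C>n$ suffices in (b) when $L$ is not Cartier. Part (a) gives the three-dimensional theorem of \cite{ct} in every dimension and characteristic.

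\begin{Cor}\label{allcurves}
Let $X$ be a normal $\QQ$-Gorenstein projective variety of dimension $n$ over $k$. If $-K_X\cdot C>n$ for every curve $C\subset X$, then $X\cong\PP^n$.
\end{Cor}

Theorem \ref{main} is deduced from a criterion in which $K_X$ need not be $\QQ$-Cartier.

\begin{Thm}\label{core}
Let $X$ be a normal projective variety of dimension $n$ over $k$, and $R\subset X_{reg}$ a complete rational curve with $-K_X\cdot R\geq n+1$. Let $U\subset X$ be an open set meeting $R$. Assume that $R$ is not numerically equivalent to a sum of two or more rational curves, one of which meets $U$. Then $X\cong\PP^n$.
\end{Thm}

This also gives the general point form of the theorem of Cho, Miyaoka and Shepherd-Barron in every characteristic.

\begin{Cor}\label{uniruled}
A smooth uniruled projective $n$-fold over $k$ other than $\PP^n$ has a covering rational curve $C$ with $-K_X\cdot C\leq n$.
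\end{Cor}

In positive characteristic, the general fiber of a morphism between smooth varieties may be non-normal or non-reduced. Since Theorem \ref{main} allows all singularities, it applies to such fibers.

\begin{Thm}\label{fibration}
Let $g:X\to Y$ be a projective morphism of normal varieties over $k$, of relative dimension $d\geq1$, with $g_*\mO_X=\mO_Y$. Assume that $-K_X$ is $\QQ$-Cartier and $g$-ample, and that $-K_X\cdot C>d$ for every rational curve $C$ contracted by $g$. Then the general scheme-theoretic fiber of $g$ is $\PP^d$.
\end{Thm}

As in \cite{ct} and \cite{fjlr}, the first task is to find a rational curve of degree $n+1$ in $X_{reg}$. We use Mori's Frobenius argument \cite{mo}, and the idea of Jovinelly, Lehmann and Riedl \cite{jlr} that a curve can be broken at many prescribed points at the cost of $n+1$ parameters each. Resolution of singularities, the minimal model program and free curves are not available to us. We replace them by dimension counts.

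The proof of Theorem \ref{core} goes as follows. As in \cite{cmsb} and \cite{ke}, we construct a finite morphism $f:\PP^n\to X$. Their construction uses the tangent map of the curves through a point, and depends on generic smoothness. Ours uses incidence geometry. We show that the conics through three points sweep out the image of a plane, and we build up $\PP^n$ one dimension at a time. If $\deg f>1$, we then find a linear automorphism or a linear vector field of $\PP^n$ over $X$. The vector field comes from a count of equations for the deformations of a line composed with Frobenius. In both cases the orbits split the class of $R$. We do not use Theorem \ref{classical}.

Section \ref{basic} contains basic facts on families of rational curves. In Section \ref{exist} we find a curve in the smooth locus. We construct $f$ in Section \ref{linear} and prove Theorem \ref{core} in Section \ref{cover}. The remaining statements are proved in Section \ref{appl}.

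\section{Unsplit classes}\label{basic}
The case $n=1$ of Theorems \ref{main} and \ref{core} is clear. In Sections \ref{basic}--\ref{cover}, $X\subset\PP^M$ is a normal projective variety of dimension $n\geq2$, and $A=\mO_X(1)$. We identify a rational curve with its normalization map. Curve classes are numerical. The non-covering rational curves of bounded degree lie in a proper closed subset of $X$.

Stable maps of given genus and class form a proper stack with finite diagonal and projective coarse space in every characteristic \cite{ao}. The maps with trivial automorphism group scheme form a quasi-projective open subscheme. We use two standard estimates for maps with image in $X_{reg}$ (\cite{ko} II.1.2 and II.1.7). For a smooth curve $C$ of genus $g$, and for an $m$-pointed stable map of genus $0$, they read
\begin{align}
\dim_{[c]} Mor(C,X)&\geq -K_X\cdot c_*C+n(1-g),\label{est1}\\
\dim_{[c]} \overline{M}_{0,m}(X)&\geq -K_X\cdot c_*C+n-3+m.\label{est2}
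\end{align}

\begin{Def}
Let $U\subset X_{reg}$ be a dense open set. A class $\beta$ is \emph{unsplit over $U$} if it is not a sum of the classes of two or more rational curves (repetitions allowed), one of which meets $U$. A \emph{$\beta$-curve} is a rational curve of class $\beta$. It is \emph{good} if it lies in $X_{reg}$ and has anticanonical degree at least $n+1$.
\end{Def}

Let $\beta$ be unsplit over $U$, put $a=A\cdot\beta$, and let $x\in U$. Let $H_x$ be the space of one-pointed stable maps of genus $0$ and class $\beta$ which send the marked point to $x$. Each of them has source $\PP^1$ and is birational onto its image. Thus $H_x$ is a projective scheme. It carries a $\PP^1$-bundle $\pi:S_x\to H_x$ with a section $\sigma$ and an evaluation map $e:S_x\to X$. Being good is an open condition on $H_x$. Let $\psi=\sigma^*\mO(-\sigma)$. Restricting to the fibers and to $\sigma$, we find
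\begin{equation}\label{psi}
e^*A\equiv a(\sigma+\pi^*\psi).
\end{equation}
The next lemma is the usual form of bend and break for such a family.

\begin{Lem}\label{bb}
The map $e$ is finite over $X\setminus\{x\}$. Consequently:
\begin{enumerate}
\item $\dim H_x\leq n-1$, and the curves of a component cover $X$ if and only if it has dimension $n-1$.
\item If $Z\subset X$ is closed and $x\notin Z$, the members of $H_x$ meeting $Z$ form a closed subset of dimension at most $\dim Z$.
\item A good member of $H_x$ has anticanonical degree $n+1$ and lies on a component of dimension $n-1$.
\end{enumerate}
\end{Lem}
\begin{proof}
Suppose that $e$ contracts a complete curve $\Gamma\not\subset\sigma$. Then $B=\pi(\Gamma)$ is a curve. Only finitely many members of $H_x$ have a given image, so $e(\pi^{-1}B)$ is a surface. By (\ref{psi}), $e^*A$ has self-intersection $a^2\,\psi\cdot B$ on $\pi^{-1}B$. Hence $\psi\cdot B>0$. As $\sigma\cdot\Gamma\geq0$, we get $e^*A\cdot\Gamma>0$, a contradiction. This proves finiteness, and (1) and (2) follow. Part (3) follows from (1) and (\ref{est2}).
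\end{proof}

We also need a test for a finite morphism to have degree one.

\begin{Lem}\label{lines}
Let $V\subset\PP^m$ be a dense open set, and $B\to V$ a finite surjective morphism with $B$ integral. Suppose that $\ell\cap V$ lifts to $B$ for a Zariski dense set of lines $\ell$. Then $B\cong V$.
\end{Lem}
\begin{proof}
We may assume $m\geq2$. As $V$ is normal, it suffices to prove $k(B)=k(V)$. After shrinking $V$, the morphism factors as a purely inseparable morphism $B\to B'$ followed by an \'etale one. The preimage in $B'$ of a general line is irreducible (\cite{jo} Th\'eor\`eme 6.3). For a dense set of lines it has a section, so $B'=V$.

If $k(B)\neq k(V)$, some $h\in k(V)$ is a $p$-th power in $k(B)$ but not in $k(V)$. Then $dh\neq0$, so $dh$ restricts to a nonzero form on a general line. But $h$ restricts to a $p$-th power on a general line which lifts.
\end{proof}

\section{Rational curves in the smooth locus}\label{exist}
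This section is devoted to the following statement.

\begin{Prop}\label{good}
Under the hypotheses of Theorem \ref{main}, there are a dense open set $U\subset X_{reg}$, a class $\beta$ which is unsplit over $U$, and a good $\beta$-curve meeting $U$.
\end{Prop}

Let $C$ be a smooth projective curve and $\mL$ a line bundle on $C$. A nonzero $s\in H^0(C,\mL)^{\oplus(M+1)}$ defines a morphism $c_s:C\to\PP^M$ once its base divisor is removed. The $s$ with $c_s(C)\subset X$, taken up to scalars, form a closed subset $Q(\mL)$ of a projective space. By a \emph{family} we mean an irreducible closed subset $V\subset Q(\mL)$ whose general member has no base point. We write $[V]$ for the class $c_{s*}[C]$ of a member without base points.

Let $s\in V$, and let $s_b$ be a one-parameter deformation of $s$ in $V$ whose general member has no base point. Resolve the resulting rational map from a smooth surface to $X$ by blowing up points. Over each base point $z$ of $s$ we obtain a tree of rational curves. Its image is a connected nonzero cycle $T_z$ of rational curves, which contains $c_s(z)$ and $\lim_b c_{s_b}(z)$. Moreover
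\begin{equation}\label{trees}
[V]=c_{s*}[C]+\sum_z[T_z].
\end{equation}

Suppose $p>0$, and let $C\subset X_{reg}$ be a smooth curve of genus $g$. For a power $q$ of $p$, let $c_q:C_q\to C\subset X$ be the $k$-linear Frobenius morphism of degree $q$. Fixing the pull-back of $A$ imposes at most $g$ conditions. So by (\ref{est1}), $c_q$ belongs to a family $V_q$ with
\begin{equation}\label{frob}
[V_q]=q[C],\qquad \dim V_q\geq -qK_X\cdot C-(n+1)g.
\end{equation}

The first lemma is used for case (a).

\begin{Lem}\label{counta}
Let $L'$ be an ample $\QQ$-Cartier divisor such that every rational curve has $L'$-degree at least $\alpha>0$. Suppose that there is no $y\in X_{reg}$ such that the rational curves through $y$ of $L'$-degree less than $2\alpha$ cover $X$. Then every family satisfies
$$\dim V\leq\frac{n}{\alpha}\,L'\cdot[V]+2n.$$
\end{Lem}
\begin{proof}
We use induction on $\deg\mL$, and may assume $\dim V>2n$. It suffices to find a family $V'$, for a line bundle of smaller degree, such that
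\begin{equation}\label{step}
\dim V-\dim V'\leq \frac n\alpha\,L'\cdot([V]-[V']).
\end{equation}

Fix $z\in C$. The rational map $ev_z:V\dashrightarrow X$, $s\mapsto s(z)$, is a linear projection. If its image has dimension $d$, its base locus $\{s(z)=0\}$ is cut out in $V$, as a set, by $d+1$ hyperplanes. Hence the base locus has a component $V_1$ of codimension $l\leq d+1\leq n+1$.

Let $j\geq1$ be the number of distinct base points of a general member of $V_1$. One of them is $z$, so fixing the base divisor imposes at most $j-1$ conditions. Fix it at a general value, take the closure of a component, and divide by this divisor. We obtain a family $V'$, and by (\ref{trees})
$$\dim V-\dim V'\leq l+j-1,\qquad L'\cdot([V]-[V'])\geq j\alpha.$$
Since $n\geq2$, the inequality (\ref{step}) holds unless
$$j=1,\qquad l=n+1,\qquad L'\cdot([V]-[V'])<2\alpha.$$

Consider this remaining case. The closure of the graph of $ev_z$ in $V\times X$ is the blow-up of the base ideal. Its exceptional divisor has pure dimension $\dim V-1$. So its fiber over a general $s\in V_1$ has dimension at least $l-1=n$, and is all of $X$. For $x\in X$, approach $(s,x)$ along a curve in the graph. The cycle $T_z$ joins $c_s(z)$ to $x$. It has degree less than $2\alpha$, so it is a single rational curve. Our hypothesis forces $c_s(z)\in X_{sing}$.

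Thus $ev_z(V')\subset X_{sing}$, which has dimension at most $n-2$. As $\dim V'\geq n$, we can repeat the construction for $V'$ at the same point $z$. This gives numbers $l'\leq n-1$ and $j'\geq1$. In the two steps together, the dimension drops by at most $2n+j'-1\leq n(j'+1)$, and the degree drops by at least $(j'+1)\alpha$. Hence (\ref{step}) holds for the second family.
\end{proof}

In case (b) we have no control over non-covering curves, so we make all the curves that we count pass through points of $U$.

\begin{Lem}\label{countb}
Assume $p>0$. Let $L$ be an ample $\QQ$-Cartier divisor and $U$ a dense open set such that every rational curve meeting $U$ has $L$-degree at least $n+1$. Suppose that some smooth projective curve $C\subset X_{reg}$ meets $U$ and satisfies $-K_X\cdot C\geq L\cdot C$. Then for some $y\in U$, the rational curves of $L$-degree $n+1$ through $y$ cover a dense subset of $X$.
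\end{Lem}
\begin{proof}
Let $\Gamma(y)$ be the union of these curves, and suppose $\dim\Gamma(y)\leq n-1$ for all $y\in U$. We write $O(1)$ for quantities bounded independently of $q$. Put
$$V=V_q,\qquad d=qL\cdot C,\qquad m=\lfloor d/(n+1)\rfloor+1.$$
Then $\dim V\geq(n+1)m-O(1)$. Choose distinct points $z_1,\dots,z_m\in c_q^{-1}(U)$. Let $\mG\subset V\times U^m$ be the closure of the graph of $(ev_{z_1},\dots,ev_{z_m})$, and let $I\subset U^m$ be its image.

For $(s,x_1,\dots,x_m)\in\mG$, the vector $s(z_i)$ is a multiple of $x_i$. So on each fiber of $\mG\to I$, the condition $s(z_i)=0$ is given by one linear form $\lambda_i$. Approach the point $(s,x_1,\dots,x_m)$ along a curve in the graph. If $\lambda_i(s)=0$, then $T_{z_i}$ contains $x_i\in U$, so its degree is at least $n+1$. If $\lambda_i(s)\neq0$, then $c_s(z_i)=x_i$.

Since $(n+1)m>d$, the forms $\lambda_1,\dots,\lambda_m$ have no common zero on any fiber. The fibers are projective, so they have dimension less than $m$. Put $t=\dim V-\dim I$. Then $t<m$ and $\dim I\leq nm$. Therefore
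\begin{equation}\label{dimI}
\dim I\geq nm-O(1),\qquad t\geq m-O(1).
\end{equation}

Every fiber has dimension at least $t$, so it contains a common zero $s$ of $\lambda_1,\dots,\lambda_t$. By (\ref{trees}), $c_s$ has degree $O(1)$. As $L$-degrees have bounded denominators, (\ref{trees}) also shows that all but $O(1)$ of the cycles $T_{z_i}$ have degree exactly $n+1$. Each of these is a single rational curve. Some $\lambda_i(s)$ is nonzero, so the image of $c_s$ meets $U$. Since $c_s$ has bounded degree, it sends only $O(1)$ points to $X\setminus U$.

Thus for every point of $I$ there is a morphism $c:C_q\to X$ of degree $O(1)$ such that
$$c(z_i)\in U\quad\text{and}\quad x_i\in\Gamma(c(z_i))$$
for all but $O(1)$ indices $i$. Such morphisms $c$ depend on $O(1)$ parameters. Hence $\dim I\leq(n-1)m+O(1)$. This contradicts (\ref{dimI}) for large $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
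Let $C$ be a general complete intersection curve. It is smooth and lies in $X_{reg}$. As $L$ is nef and not numerically trivial, $-K_X\cdot C\geq L\cdot C>0$.

In case (a), put $U=X_{reg}$. Choose a rational $\alpha>n$ such that every rational curve has $L$-degree at least $\alpha$. Choose a rational $\epsilon>0$ so small that $L'=L+\epsilon A$ satisfies $\frac n\alpha L'\cdot C<L\cdot C$. Call a rational curve short if its $L'$-degree is less than $2\alpha$.

In case (b), choose $U\subset X_{reg}$ disjoint from the non-covering rational curves of $L$-degree at most $n+1$. Call a rational curve short if its $L$-degree is $n+1$.

In both cases, short curves have finitely many classes, and these are unsplit over $U$. We claim that for some $y\in U$ the short curves through $y$ cover a dense subset of $X$. For $p>0$, this follows from Lemma \ref{counta} and (\ref{frob}) in case (a), and from Lemma \ref{countb} in case (b).

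For $p=0$, spread the data out over a finitely generated subring $S\subset k$. Normality, the ampleness of $L'$ or $L$, and the conditions on $C$ persist over a dense open subset of $Spec\,S$. So does the lower bound on degrees in either lemma, because it asserts that a scheme of finite type is empty. The claim concerns curves of bounded degree, so it is a constructible condition on $Spec\,S$. It holds at a dense set of closed points, hence at the generic point.

So there is a class $\beta$, unsplit over $U$, such that $H_y$ has a component whose curves cover $X$. Let $R$ be a general member of it. By Lemma \ref{bb}, $R$ does not meet $X_{sing}$. It is not contained in the support of $\Delta$, so $-K_X\cdot R\geq L\cdot R>n$. Hence $R$ is good.
\end{proof}

\section{Linear subspaces}\label{linear}
\begin{assumptions}\label{assu}
In this section and the next, $\beta$ is a class which is unsplit over a dense open set $U\subset X_{reg}$, and some good $\beta$-curve meets $U$.
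\end{assumptions}

Call a morphism $g:\PP^m\to X$ \emph{linear} if it maps some line birationally onto a good curve meeting $U$. Then $g^*A\cong\mO(a)$, so $g$ is finite, and every line has class $\beta$. The set $g^{-1}(X_{sing})$ misses a line, so it has codimension at least two. Hence a general line through any point of $g^{-1}(U)$ maps birationally onto a good curve.

\begin{Prop}\label{Pn}
There is a linear morphism $f:\PP^n\to X$.
\end{Prop}

The main step is to show that two good curves which meet span a plane.

\begin{Lem}\label{plane}
Let $x_0,x_1,x_2\in U$ be distinct points which do not lie on one $\beta$-curve. For $i=1,2$, let $r_i:\PP^1\to X$ be a good curve with $r_i(0)=x_0$ and $r_i(\infty)=x_i$. Then there are a linear morphism $g:\PP^2\to X$ and parametrized lines $j_1,j_2:\PP^1\to\PP^2$ such that $j_1(0)=j_2(0)$ and $g\circ j_i=r_i$.
\end{Lem}
\begin{proof}
In $\PP^2$, the conics which pass through the three coordinate points at given parameters $t_0,t_1,t_2$ are
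\begin{equation}\label{conic}
t\longmapsto\Big(\frac{\lambda_0}{t-t_0}:\frac{\lambda_1}{t-t_1}:\frac{\lambda_2}{t-t_2}\Big).
\end{equation}
We shall recover this formula on $X$. In this proof $\{i,j,l\}=\{0,1,2\}$.

\smallskip
\noindent\emph{Step 1: broken conics.} Let $\mK$ be the space of stable maps of genus $0$ and class $2\beta$ with three marked points $s_i$ mapping to $x_i$. Say that a node has \emph{type $i$} if it separates $s_i$ from $s_j$ and $s_l$, and both sides have class $\beta$. We call the side containing $s_i$ a \emph{tooth}. Let $D_i\subset\mK$ be the closed set of maps with a node of type $i$.

Consider a member of $D_i$. As $\beta$ is unsplit, each side has exactly one non-contracted component, and this maps birationally onto a $\beta$-curve. On the side of $s_j$ and $s_l$, it is one of the finitely many $\beta$-curves through $x_j$ and $x_l$ (Lemma \ref{bb}). This curve misses $x_i$, so the node does not map to $x_i$. Hence the tooth is irreducible, and the image of the node determines it up to finitely many choices. So $\dim D_i\leq1$.

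There is at most one contracted component. If it exists, it carries one of $s_j,s_l$ and two nodes. The map then consists of two teeth attached to this component. It follows that members of $D=D_0\cup D_1\cup D_2$ have no automorphisms, and have only nodes of types $0,1,2$, at most one of each. It also follows that $D_i\cap D_j$ is finite and $D_0\cap D_1\cap D_2=\emptyset$.

A node of a nearby map is a deformation of one of these nodes. So $D$ has a quasi-projective open neighborhood $\mK^\circ$ in which the maps outside $D$ have smooth source. The universal curve has a local equation $uv=\delta_i$ at a node of type $i$, and $D_i$ is locally the zero set of $\delta_i$. Thus $\mK^\circ$ has dimension at most two along $D$.

Attach $r_1$ and $r_2$, at their points $0$, to a contracted component carrying $s_0$, and put $s_1,s_2$ at their points $\infty$. This gives a point $\tau_0\in D_1\cap D_2$. By (\ref{est2}),
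$$\dim_{\tau_0}\mK^\circ\geq2(n+1)+n-3n=2.$$
Let $T$ be the normalization of a two-dimensional component through $\tau_0$. The equations $\delta_i$ define effective Cartier divisors on $T$ with complete supports. We still call them $D_i$.

\smallskip
\noindent\emph{Step 2: two maps to $\PP^2$.} Let $\pi:\mC\to T$ be the universal curve, with sections $s_i$ and evaluation map $e:\mC\to X$. Fix distinct $t_0,t_1,t_2\in k$. Contracting the teeth gives $\theta:\mC\to\PP^1$ with $\theta(s_i)=t_i$. We have
$$\theta^*(t_i)=s_i+E_i,\qquad \pi^*D_i=E_i+E_i'.$$
Here $E_i$ and $E_i'$ are effective Cartier divisors, supported on the teeth of type $i$ and on the opposite sides. At the node their equations are $u=0$ and $v=0$. Put
$$N_i=s_j+s_l+E_i'.$$
Then $N_i$ has degree two on every fiber, has degree one on every tooth, and is disjoint from $s_i$. So $e^*A(-aN_i)$ has degree zero on every component of every fiber, and is trivial along $s_i$. The fibers have genus zero, so
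\begin{equation}\label{relation}
e^*A\cong\mO_{\mC}(aN_i).
\end{equation}
From the definitions,
$$N_i-N_0=\pi^*(D_i-D_0)+\theta^*(t_0)-\theta^*(t_i).$$
Hence $a(D_i-D_0)$ is principal. Replacing $T$ by a finite normal cover, we may extract $a$-th roots and write $D_i-D_0=\operatorname{div}(\lambda_i)$, with $\lambda_0=1$.

The $D_i$ have no common point. So $\lambda=(\lambda_0:\lambda_1:\lambda_2)$ is a morphism $T\to\PP^2$ which pulls back the coordinate lines to the $D_i$. It is dominant, since $D_1\cap D_2$ is a nonempty finite fiber. The $N_i$ have no common point either: such a point would lie on no $s_i$, hence on every $E_i'$. So (\ref{conic}), with $t=\theta$, defines a morphism $\mu:\mC\to\PP^2$ which pulls back the coordinate lines to the $N_i$. By (\ref{relation}),
\begin{equation}\label{same}
e^*A\cong\mu^*\mO(a).
\end{equation}

\smallskip
\noindent\emph{Step 3: the conics sweep out a surface.} Extend $\lambda$ to a morphism $\bar\lambda$ on a projective compactification $\bar T$. The preimage of the line $\{\lambda_1=0\}$ is connected (\cite{jo} Th\'eor\`eme 7.1). Its intersection with $T$ is $D_1$, which is complete and nonempty. So the preimage is $D_1$. Hence the closed set $\bar\lambda(\bar T\setminus T)$ misses a line, and is finite. Therefore $\pi^{-1}\lambda^{-1}(\Lambda)$ is complete for a general line $\Lambda$.

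For a general $w\in\PP^2$, the points $(w_i(t-t_i))_i$, with $t\in\PP^1$, form a general line $\Lambda_w$. The fiber $\mu^{-1}(w)$ lies over $\Lambda_w$, so it is complete. By (\ref{same}), $e$ maps it to a finite set. Thus the closure $B$ of the image of $(\mu,e):\mC\to\PP^2\times X$ is a surface.

For general $\Lambda$, the image under $\mu$ of the complete surface $\pi^{-1}\lambda^{-1}(\Lambda)$ contains infinitely many conics (\ref{conic}), so it is $\PP^2$. Hence this surface maps onto $B$. By (\ref{same}), the pull-backs of $A$ and $\mO(a)$ to $B$ are numerically equivalent. No curve of $B$ is contracted by both projections, so $B\to\PP^2$ is finite.

\smallskip
\noindent\emph{Step 4: the surface is a plane.} A general conic (\ref{conic}) is the isomorphic image of a fiber of $\pi$, so it lifts to $B$. The standard Cremona transformation is an automorphism of the complement of the coordinate triangle, and it takes these conics to general lines. By Lemma \ref{lines}, $B\to\PP^2$ is birational. Being finite, it is an isomorphism. Thus $e=g\circ\mu$ for a morphism $g:\PP^2\to X$.

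Finally, take a fiber of $\pi$ over $\tau_0$. The map $\mu$ contracts its central component and has degree one on each tooth. The restrictions of $\mu$ to the teeth are the required $j_1$ and $j_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pn}]
A good curve meeting $U$ is a linear morphism from $\PP^1$. Given a linear $g:\PP^m\to X$ with $m<n$, we construct one from $\PP^{m+1}$.

Take $y\in g^{-1}(U)$. By Lemma \ref{bb}, the good curves through $g(y)$ cover a dense subset of $X$. So one of them contains a point $x\in U\setminus g(\PP^m)$. This curve and $y$ define a point of $S_x\times_X\PP^m$. The fiber product is finite over $\PP^m$ by Lemma \ref{bb}. It has dimension at least $m$ at our point, because $S_x$ has dimension $n$ there and $g(y)$ is smooth. Let $B$ be an $m$-dimensional component through this point, with its reduced structure. It surjects onto $\PP^m$.

A general $b\in B$ lies on no other component. It consists of a point $y_b\in g^{-1}(U)$ and a good curve $r_2$ with $r_2(0)=g(y_b)$ and $r_2(\infty)=x$. Let $\ell$ be a general line through $y_b$, and let $r_1=g|_\ell$, parametrized so that $0$ is $y_b$ and $\infty$ is general. The curve $g(\ell)$ misses $x$, and only finitely many $\beta$-curves join $g(y_b)$ to $x$. So Lemma \ref{plane} applies.

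In the resulting plane, join $j_2(\infty)$ to the points of the line $j_1$. This defines a lift of $\ell$ to $S_x\times_X\PP^m$. The lift passes through $b$, so it lies in $B$. By Lemma \ref{lines}, $B\cong\PP^m$.

Pull back $S_x\to H_x$ to $B$. We get a $\PP^1$-bundle over $\PP^m$ with two sections. One is $\sigma$, which is contracted to $x$. The other maps to $X$ by $g$, so it is disjoint from $\sigma$. Restricting (\ref{psi}) to it shows that $\psi$ pulls back to $\mO(1)$. Hence the bundle is the blow-up of $\PP^{m+1}$ at a point, with exceptional divisor $\sigma$. The evaluation map descends to a linear morphism $\PP^{m+1}\to X$.
\end{proof}

\section{Automorphisms and vector fields}\label{cover}
Write $P=\PP^n$, and fix a linear $f:P\to X$. Taking norms shows that $X$ is $\QQ$-factorial. So $-K_X\cdot\beta=n+1$, and every $\beta$-curve in $X_{reg}$ is good. For $y\in f^{-1}(U)$, let $P_y\cong\PP^{n-1}$ be the space of lines through $y$, and $\varphi_y:P_y\to H_{f(y)}$ the morphism induced by $f$.

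\begin{Lem}\label{universal}
Let $x\in U$.
\begin{enumerate}
\item $H_x$ has exactly one component of dimension $n-1$.
\item For each $y\in f^{-1}(x)$, the map $\varphi_y$ is the normalization of this component with its reduced structure.
\item The group $Aut(P/X)$ acts transitively on $f^{-1}(x)$.
\end{enumerate}
\end{Lem}
\begin{proof}
We have $\varphi_y^*\psi=\mO(1)$. So $\varphi_y$ is finite, and its image is a component of dimension $n-1$. Take general members $r_1,r_2$ of two such components. They have distinct images, and they are good by Lemma \ref{bb}(2). Choose a general point $x_1$ on $r_1$, and then a general point $x_2$ on $r_2$. Lemma \ref{plane} applies with $x_0=x$. The lines through $j_1(0)$ give an irreducible curve in $H_x$ containing $r_1$ and $r_2$. Each $r_i$ lies on only one component, so (1) follows.

Let $\tilde H$ be the normalization of this component. The degree of $P_y\to\tilde H$, multiplied by the integer $\psi^{n-1}\cdot\tilde H$, is $1$. This proves (2).

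For $y,y'\in f^{-1}(x)$, part (2) identifies the blow-ups of $P$ at $y$ and at $y'$ with the universal curve over $\tilde H$. The identifications respect the exceptional divisors and the maps to $X$. This proves (3).
\end{proof}

So either $Aut(P/X)$ is nontrivial, or $f$ is purely inseparable. The next proposition deals with the second case.

\begin{Prop}\label{field}
Suppose that $f$ is purely inseparable of degree greater than one. Then $\mF=(\Omega_{P/X})^\vee\subset T_P$ is a nonzero trivial vector bundle.
\end{Prop}

We keep this hypothesis until the proposition is proved. The map $f$ is injective, and $\mF$ is a saturated subsheaf of some rank $s\geq1$. Let $\mN\subset\Omega_P$ be its annihilator. Both sheaves are reflexive, so both are locally free on an open set $P'$ whose complement has codimension at least three.

Let $W\subset f^{-1}(U)$ be the open set where $\Omega_{P/X}$ is locally free. On $W$, the sheaf $\mN$ is the image of $f^*\Omega_X$. It has local bases $dh_1,\dots,dh_{n-s}$, where the $h_j$ are functions on $X$.

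\begin{Lem}\label{degzero}
$\mF$ is trivial on a general line. In particular $\deg\mF=0$ and $\deg\mN^\vee=n+1$.
\end{Lem}
\begin{proof}
Let $\ell$ be a general line through a point $y\in W$. Suppose that $\mF|_\ell$ has a summand of positive degree. Then it has a nonzero section vanishing at $y$. This section is not tangent to $\ell$, since $f|_\ell$ is birational. So it defines a nonzero tangent vector to $P_y$ at $\ell$, and this vector is killed by $d\varphi_y$. But $\varphi_y$ is generically an immersion by Lemma \ref{universal}(2). Hence there is no such summand. The sheaf $\Omega_{P/X}|_\ell$ is the sum of $(\mF|_\ell)^\vee$ and a torsion sheaf, so it is globally generated.

Over $X_{reg}$ the map $f$ is flat. There its dualizing sheaf $\mO(K_P-f^*K_X)$ is trivial, because it has degree zero on $\ell$. By duality, $f_*\mO_P$ is self-dual on $X_{reg}$. So the algebra $\mathcal A=(f^*f_*\mO_P)|_\ell$ has degree zero.

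The spectrum of $\mathcal A$ is $\ell\times_XP$. Let $J\subset\mathcal A$ be the ideal of the diagonal section. It is nilpotent, $\mathcal A/J=\mO_\ell$, and $J/J^2=\Omega_{P/X}|_\ell$. Each $J^i/J^{i+1}$ is a quotient of $Sym^i(J/J^2)$. So it is globally generated and has nonnegative degree, where torsion is counted by its length. These degrees add up to zero. Hence $\Omega_{P/X}|_\ell$ has degree zero, and is trivial.
\end{proof}

\begin{Lem}\label{nojump}
$\mF$ is trivial on every line $\ell\subset P'$ which meets $W$.
\end{Lem}
\begin{proof}
Let $\Phi:\PP^1\to\PP^1$ be $t\mapsto t^p$. Identify $\ell$ with $\PP^1$, and let $c_0:\PP^1\to P$ be the composite of $\Phi$ with the inclusion of $\ell$. Let $\mM$ be the space of morphisms $\PP^1\to P'$ of degree $p$. It is smooth of dimension $(p+1)(n+1)-1$.

Let $Z\subset\mM$ be the largest closed subscheme over which the map
$$\omega:c^*\mN\to c^*\Omega_P\to\Omega_{\PP^1}$$
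vanishes, where $c$ is the universal morphism. It contains the set $Z_0$ of maps $c_1\circ\Phi$ with $c_1$ of degree one. This $Z_0$ is smooth and irreducible, of dimension $2n+1$ and codimension $(p-1)(n+1)$. We show that $Z=Z_0$ as schemes near $c_0$.

\smallskip
\noindent\emph{Step 1: $Z$ is defined at $c_0$ by $(p-1)(n+1)$ equations.} Let $\mathfrak m$ be the maximal ideal of $\mO_{\mM,c_0}$, and $I$ the ideal of $Z$. Then $\omega$ defines an element
$$\bar\omega\in H^0(\PP^1,c_0^*\mN^\vee\otimes\Omega_{\PP^1})\otimes_k I/\mathfrak mI
=H^0(\ell,\mN^\vee|_\ell\otimes\Phi_*\Omega_{\PP^1})\otimes_k I/\mathfrak mI.$$
The ideal $I$ is the smallest one modulo which $\omega$ vanishes. So the rank of the tensor $\bar\omega$ is $\dim I/\mathfrak mI$.

Near the generic point of $\PP^1$, the components of $\omega$ are $\partial_t(h_j\circ c)\,dt$. Since $\partial_t^p=0$, their coefficients are killed by $\partial_t^{p-1}$. The same then holds for $\bar\omega$. On $k(t)$, the kernel of $\partial_t^{p-1}$ is the image of $\partial_t$. So $\bar\omega$ generically takes values in $\mN^\vee|_\ell\otimes\mathcal B$, where
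$$\mathcal B\cong\Phi_*\mO/\mO\cong\mO(-1)^{\oplus(p-1)}$$
is the sheaf of exact forms. By the Cartier isomorphism, $\mathcal B$ is a subbundle of $\Phi_*\Omega_{\PP^1}$. Hence $\bar\omega$ takes values in $\mN^\vee|_\ell\otimes\mathcal B$ everywhere.

The map $T_P|_\ell\to\mN^\vee|_\ell$ is generically surjective. So all summands of $\mN^\vee|_\ell$ are positive, and $h^0(\mN^\vee|_\ell(-1))=\deg\mN^\vee=n+1$. Therefore
$$\dim I/\mathfrak mI\leq h^0(\mN^\vee|_\ell\otimes\mathcal B)=(p-1)(n+1).$$

\smallskip
\noindent\emph{Step 2: $Z=Z_0$ as sets near $c_0$.} Let $Z_1$ be a component of $Z$ through $c_0$. By Step 1, $\dim Z_1\geq2n+1$. Choose $t_0$ with $c_0(t_0)\in W$, and let $c\in Z_1$ be any map with $y=c(t_0)\in W$. The derivative of $f\circ c$ vanishes, so $f\circ c=r\circ\Phi$ for a morphism $r$ of class $\beta$. As $f$ is injective, $r$ determines $c$.

The members of $Z_1$ which send $t_0$ to $y$ form a set of dimension at least $n+1$ at $c$. The map $c\mapsto(r,\Phi(t_0))$ from this set to $H_{f(y)}$ has fibers of dimension at most two. So $r$ lies on a component of $H_{f(y)}$ of dimension $n-1$. By Lemma \ref{universal}, $r=f\circ c_1$ for a parametrized line $c_1$. Hence $c=c_1\circ\Phi\in Z_0$.

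\smallskip
\noindent\emph{Step 3: tangent spaces.} Let $c=c_1\circ\Phi\in Z_0$ meet $W$, and let $v\in H^0(c^*T_P)$. On the first order deformation given by $v$, the form $dh_j$ pulls back to $\varepsilon\,d\langle dh_j,v\rangle$. So $v$ is tangent to $Z$ if and only if its image in $H^0(c^*\mN^\vee)$ lies in $\Phi^*H^0(c_1^*\mN^\vee)$. It is tangent to $Z_0$ if and only if $v\in\Phi^*H^0(c_1^*T_P)$.

For general $c_1$, the sheaf $c^*\mF$ is a trivial subbundle of $c^*T_P$ with quotient $c^*\mN^\vee$. So the tangent space to $Z$ at $c$ has dimension at most
$$s+h^0(c_1^*\mN^\vee)=s+(n+1)+(n-s)=2n+1.$$
Thus $Z$ is generically reduced along $Z_0$. By Steps 1 and 2, it is a complete intersection at $c_0$. Hence it is reduced there, and $Z=Z_0$ near $c_0$.

Now suppose that $\mF|_\ell$ is not trivial. It has degree zero, so it has a nonzero section $\xi$ vanishing at $\infty$. Then $v=t\cdot\Phi^*\xi$ is a regular section of $c_0^*\mF$. It is tangent to $Z$. It is not tangent to $Z_0$, because $t\notin k(t^p)$. This is a contradiction.
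\end{proof}

\begin{proof}[Proof of Proposition \ref{field}]
We use the classical argument of \cite{oss} Theorem I.3.2.1. Fix $y\in W$. The lines through $y$ which lie in $P'$ form an open set $P_y'\subset P_y$ whose complement has codimension at least two. Pull $\mF$ back to the blow-up of $P$ at $y$. By Lemma \ref{nojump}, over $P_y'$ it is the pull-back of a vector bundle on $P_y'$. Restricting to the exceptional divisor shows that this bundle is trivial. So the reflexive sheaf $\mF$ is trivial outside a set of codimension at least two, and hence is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Replace $U$ by $U\cap X_{reg}$, and put $\beta=[R]$. Assumptions \ref{assu} hold, so we have $f:P\to X$ as above. Since $X$ is normal, it suffices to show $\deg f=1$. Suppose not.

If the finite group $Aut(P/X)$ is nontrivial, it has an element of prime order $r$. Otherwise $H^0(\mF)\neq0$ by Lemma \ref{universal} and Proposition \ref{field}, and we put $r=p$. This space is closed under $p$-th powers. On the span of a nonzero element and its iterated $p$-th powers, the map $\xi\mapsto\xi^p$ is $p$-linear. So there is a nonzero $\xi\in H^0(\mF)$ with $\xi^p=\xi$ or $\xi^p=0$.

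Represent the automorphism or the vector field by a matrix. After multiplying by or adding a scalar, we are in one of the following cases. Here the $w_i$ are integers with $0\leq w_i<r$, not all equal, and $B\neq0$ is a matrix with $B^p=0$. In each case we list a curve $c$ through a point $y$.
$$
\begin{array}{lll}
(1)&\text{automorphism }\operatorname{diag}(\zeta^{w_i}),\ \zeta\text{ of order }r\neq p,& c(t)=(t^{w_i}y_i)_i;\\[2pt]
(2)&\text{automorphism }1+B,\ r=p,& c(t)=\sum_{j<p}\binom tjB^jy;\\[2pt]
(3)&\text{vector field }\operatorname{diag}(w_i),& c(t)=(t^{w_i}y_i)_i;\\[2pt]
(4)&\text{vector field }B,& c(t)=\sum_{j<p}\frac{t^j}{j!}B^jy.
\end{array}
$$
In (1), $f\circ c$ is invariant under $t\mapsto\zeta t$. In (2), it is invariant under $t\mapsto t+1$. In (3) and (4), its derivative vanishes, since $c$ is tangent to $\xi$. So in every case $f\circ c$ factors through a map $\PP^1\to\PP^1$ of degree $r$.

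For general $y$, the curve $c$ meets $f^{-1}(U)$ and has degree $d$ with $1\leq d<r$. We obtain a morphism $u:\PP^1\to X$ of class $\frac dr\beta$ whose image meets $U$.

There is also a line on which $f$ factors through a map of degree $r$. In (1) and (3), join two coordinate points of different weights. In (2) and (4), take the curve $c$ for a point $y$ with $By\neq0$ and $B^2y=0$. We obtain $u':\PP^1\to X$ of class $\frac1r\beta$. Then
$$\beta=u_*[\PP^1]+(r-d)\,u'_*[\PP^1].$$
This is impossible, since $\beta$ is unsplit over $U$.
\end{proof}

\section{Numerical criteria and fibrations}\label{appl}
\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{allcurves}]
Proposition \ref{good} and Theorem \ref{core} give $X\cong\PP^n$. A line has $L$-degree $n+1-\deg\Delta$, which gives the statements on $\Delta$. The corollary is case (a) with $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uniruled}]
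Let $a$ be the least degree of a covering rational curve with respect to a very ample divisor. Let $U$ be a dense open set which is disjoint from all rational curves of smaller degree. Choose a covering rational curve $R$ of degree $a$ meeting $U$. Its class is unsplit over $U$. As $X\not\cong\PP^n$, Theorem \ref{core} gives $-K_X\cdot R\leq n$.
\end{proof}

For the last theorem we use a result of Tanaka (\cite{ta1}; \cite{ta2} Theorem 3.16). Let $F$ be a normal projective variety over a field $K$ with $H^0(F,\mO_F)=K$. Let $Z$ be the normalization of $(F_{\bar K})_{red}$, and $\nu:Z\to F$ the induced map. Then $K_Z+\Gamma\sim\nu^*K_F$ for an effective integral divisor $\Gamma$, which can be chosen nonzero if $F_{\bar K}$ is not normal.

\begin{proof}[Proof of Theorem \ref{fibration}]
Apply this to the generic fiber $F$ of $g$. The divisor $-(K_Z+\Gamma)$ is $\QQ$-Cartier and ample. A rational curve on $Z$ gives a nonconstant morphism $\PP^1\to F_{\bar K}$. This specializes to a morphism of the same degree from $\PP^1$ to a closed fiber of $g$. Hence every rational curve on $Z$ has $-(K_Z+\Gamma)$-degree greater than $d$.

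By Theorem \ref{main}(a) over $\bar K$, we have $Z\cong\PP^d$ and $\deg\Gamma<1$. So $\Gamma=0$, and $F_{\bar K}$ is normal. Thus $F_{\bar K}\cong\PP^d$, and the same holds for the general closed fiber.
\end{proof}

The bound in Theorem \ref{fibration} is sharp even for smooth $X$ and $Y$. For $p=2$, consider the threefold $\{\sum x_iy_i^2=0\}\subset\PP^2\times\PP^2$ and its first projection. Every fiber is a double line, and the reduced line has anticanonical degree one.

\begin{thebibliography}{99}
\bibitem{ao} D. Abramovich and F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001), 89--100.
\bibitem{ch} J.-C. Chen, \emph{Characterizing projective spaces for varieties with at most quotient singularities}, Bull. Inst. Math. Acad. Sin. (N.S.) 12 (2017), 297--314.
\bibitem{ct} J.-C. Chen and H.-H. Tseng, \emph{Note on characterization of projective spaces}, arXiv:math/0509649.
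\bibitem{cmsb} K. Cho, Y. Miyaoka and N. I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002), 1--88.
\bibitem{fjlr} O. Fujino, E. Jovinelly, B. Lehmann and E. Riedl, \emph{A characterization of projective space via lengths of extremal rays}, arXiv:2602.22192.
\bibitem{jo} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.
\bibitem{jlr} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Optimal bounds in Bend-and-Break}, preprint, 2025.
\bibitem{kk} Y. Kachi and J. Koll\'ar, \emph{Characterizations of $\PP^n$ in arbitrary characteristic}, arXiv:math/0003230.
\bibitem{ke} S. Kebekus, \emph{Characterizing the projective space after Cho, Miyaoka, Mori and Shepherd-Barron}, Complex Geometry (G\"ottingen, 2000), Springer, 2002, 147--155.
\bibitem{ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
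\bibitem{mo} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979), 593--606.
\bibitem{mu} T. Murayama, \emph{Frobenius--Seshadri constants and characterizations of projective space}, arXiv:1701.00511.
\bibitem{oss} C. Okonek, M. Schneider and H. Spindler, \emph{Vector bundles on complex projective spaces}, Progr. Math. 3, Birkh\"auser, 1980.
\bibitem{ta1} H. Tanaka, \emph{Behavior of canonical divisors under purely inseparable base changes}, arXiv:1502.01381.
\bibitem{ta2} H. Tanaka, \emph{Invariants of algebraic varieties over imperfect fields}, arXiv:1903.10113.
\bibitem{zh} Z. Zhuang, \emph{Fano varieties with large Seshadri constants in positive characteristic}, arXiv:1707.02682.
\end{thebibliography}
\end{document}
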